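# Uniqueness of the blow-down, with the sharp rate, for planar Allen–Cahn systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ have finitely many nondegenerate wells in $\mathbb R^m$. We prove that every bounded entire solution of $\Delta u=\nabla W(u)$ in the plane whose potential energy grows at most linearly along one sequence of radii has a unique blow-down. No minimality is assumed. The blow-down consists of finitely many sectors, and the $L^1$ rate of convergence is $R^{-1}\log R$. This rate is optimal, even for minimizers. For minimizers under the strict triangle inequality the rate is exactly $R^{-1}$. If in addition $m=2$, each interface converges to a single heteroclinic connection, without any uniqueness or nondegeneracy assumption on the connections.

## 1. Introduction

We study bounded solutions of
$$\Delta u=\nabla W(u),\qquad u:\mathbb R^2\to\mathbb R^m, \tag{1}$$
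under the following standing hypothesis.

**(W)** $W\in C^2(\mathbb R^m;[0,\infty))$, the set of wells $A=\{W=0\}$ is finite and nonempty, and $D^2W(a)$ is positive definite for each $a\in A$.

Write $e(u)=\frac12|\nabla u|^2+W(u)$, $E(u,\Omega)=\int_\Omega e(u)$ and $u_R(x)=u(Rx)$. We call $u$ a *minimizer* if $E(u,\Omega)\le E(u+\phi,\Omega)$ for all bounded open $\Omega$ and all $\phi\in C^1_c(\Omega;\mathbb R^m)$.

Let $\sigma(p,q)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over Lipschitz paths from $p$ to $q$. For wells $a,b$ this is also the infimum of the action $\mathcal J(U)=\int_{\mathbb R}\frac12|U'|^2+W(U)$ over curves from $a$ to $b$. A curve attaining it is a *minimizing connection*. The strict triangle inequality is the condition

**(T)** $\sigma(a,b)<\sigma(a,a')+\sigma(a',b)$ for all distinct $a,a',b\in A$.

### Previous results

For three wells in $\mathbb R^2$, Alikakos and Geng [1] and Sandier and Sternberg [11] constructed minimizers whose rescalings $u_R$ converge along subsequences to a triple junction.

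Geng [4] proved that this limit is unique. His argument uses minimality and confines the diffuse interface to a width $O(R^\beta)$, with $\frac56\le\beta<1$. In [5] he obtained width $O(1)$ and convergence to a connection along each interface. This requires additional hypotheses, including uniqueness of the connections up to translation; see also [6, Proposition 2.6].

The paper [6] classifies the minimizers for one explicit potential, and [9] treats minimizers in a half-plane. Alikakos, Fusco and Geng [2] construct four-junction minimizers that converge to their blow-down at the rate $R^{-1/12}$.

For solutions that are not minimizers, Bethuel [3] proved a clearing-out theorem and showed that subsequential limits of the potential energy are stationary varifolds. This does not compare different subsequences. For the scalar equation, uniqueness of the blow-down under linear energy growth follows from Modica's inequality $\frac12|\nabla u|^2\le W(u)$; see Wang [14]. That inequality can fail for systems [13].

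### New results

Fix $\delta,\lambda>0$ such that the wells are more than $4\delta$ apart and $D^2W\ge\lambda\,\mathrm{Id}$ within distance $\delta$ of $A$. The *diffuse interface* is
$$I=\{x:\operatorname{dist}(u(x),A)\ge\delta\}.$$

**Theorem 1.** *Let $u$ be a bounded nonconstant solution of (1) with*
$$\liminf_{R\to\infty}\frac1R\int_{B_R}W(u)<\infty. \tag{2}$$
*Then there are $N\ge2$ distinct unit vectors $\xi_1,\dots,\xi_N$ in counterclockwise order, numbers $\tau_j>0$ and wells $b_j$ with the following properties. Let $\Sigma=\bigcup_j[0,\infty)\xi_j$, let $S_j$ be the open sector from $\xi_j$ to $\xi_{j+1}$ (indices modulo $N$), and put $u_\infty=\sum_jb_j\mathbf 1_{S_j}$.*

*(a) $\operatorname{dist}(x,\Sigma)\le C\log(2+|x|)$ for $x\in I$, and*
$$|u(x)-b_j|+|\nabla u(x)|\le C(2+|x|)^Ce^{-c\operatorname{dist}(x,\Sigma)}\quad\text{in }S_j.$$

*(b) $\|u_R-u_\infty\|_{L^1(B_1)}\le CR^{-1}\log R$ for $R\ge2$. In particular $u_R\to u_\infty$ in $L^1_{\rm loc}$.*

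*(c) As $R\to\infty$, the measures $2RW(u_R)\,dx$ converge weakly to $\sum_j\tau_j\mathcal H^1|_{[0,\infty)\xi_j}$. Moreover $\sum_j\tau_j\xi_j=0$.*

Consequently $\lim_{R\to\infty}R^{-1}\int_{B_R}W(u)$ exists in $[0,\infty]$ for every bounded solution. Some growth hypothesis is needed for (b), as periodic solutions show.

Let $\nu_j$ be $\xi_j$ rotated by $+\pi/2$.

**Theorem 2.** *Let $u$ be a bounded nonconstant minimizer. Then Theorem 1 applies and $\tau_j=\sigma(b_{j-1},b_j)$. If (T) holds, then:*

*(a) $I$ lies within bounded distance of $\Sigma$, and $|u-b_j|+|\nabla u|\le Ce^{-c\operatorname{dist}(\cdot,\Sigma)}$ in $S_j$. For large $R$,*
$$cR^{-1}\le\|u_R-u_\infty\|_{L^1(B_1)}\le CR^{-1}.$$

*(b) As $s\to\infty$, every $C^2_{\rm loc}$ limit point of the curves $t\mapsto u(s\xi_j+t\nu_j)$ is a minimizing connection from $b_{j-1}$ to $b_j$.*

*(c) These curves converge to a single connection if $m\le2$. The same holds for any $m$ if there are at most countably many such connections up to translation.*

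**Theorem 3.** *The polynomial*
$$W(v,w)=\tfrac12(1-v^2)^2+\tfrac12w^2(1-w^2)^2+\tfrac12(1-v^2)^2(1-w^2)^2$$
*satisfies (W) and admits a bounded minimizer with $u_\infty(x,y)=(\operatorname{sgn}x,\operatorname{sgn}y)$ and*
$$\|u_R-u_\infty\|_{L^1(B_1)}\ge cR^{-1}\log R\quad\text{for all large }R.$$

Theorem 1 removes from the uniqueness theorem of [4] the minimality of $u$ and all restrictions on the number of wells, the surface tensions and the target dimension.

The hypotheses of [4] are $m=2$ and three nondegenerate wells with equal tensions, so they imply (W) and (T). Theorem 2 therefore gives the optimal rate in [4], and it gives the conclusions quoted above from [5] without their additional hypotheses. It also improves the rate $R^{-1/12}$ of [2] to $R^{-1}$. Theorem 3 shows that Theorem 1(b) is sharp and that (T) cannot be dropped from Theorem 2(a).

### Method

We use the Airy potential $\Phi$ of the stress tensor, as in [13, 14]. For systems it is subharmonic, but Modica's inequality is no longer available to make it convex. The main new observation is that a flat paraboloid can touch $\Phi$ from above only far from $I$, where $D^2\Phi$ is exponentially small. Sup-convolution [10] then shows that $\Phi$ is convex up to a logarithmic error.

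The proofs use only standard elliptic theory and functional analysis. In particular, we include a short proof of the form of Bethuel's clearing-out theorem that we need.

## 2. The Airy potential and clearing-out

Let $u$ be a bounded solution. Put $\mu=2W(u)\,dx$ and $d(x)=\operatorname{dist}(x,I)$. In this section constants depend only on $W$, $\delta$ and $\sup|u|$. Later they may depend on $u$.

Elliptic estimates bound $u$ in $C^{2,1/2}(\mathbb R^2)$. The gradient bound gives
$$\mu(B_1(x))\ge c\qquad(x\in I). \tag{3}$$

**Lemma 4.** *If $4\le\rho\le d(x)$, then*
$$e(u)(x)\le Ce^{-c\rho}\mu(B_\rho(x)). \tag{4}$$
*Moreover, at every point $x$,*
$$\operatorname{dist}(u,A)+|\nabla u|+|D^2u|\le Ce^{-cd(x)},\qquad e(u)\le C\mu(B_5(x)). \tag{5}$$

*Proof.* On $B_\rho(x)$ the map $u$ stays within $\delta$ of one well $a$. There $f=|u-a|^2$ satisfies $\Delta f\ge2\lambda f$ and $f\le CW(u)$. The mean value inequality gives $f\le C\mu(B_\rho(x))$ on $B_{\rho-1}(x)$.

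Comparison with a multiple of $\sum_{i=1}^2\cosh(\sqrt{2\lambda}(y_i-x_i))$ gives $f\le Ce^{-c\rho}\mu(B_\rho(x))$ on $B_2(x)$. Since $|\nabla W(u)|\le C|u-a|$, interior estimates give the same bound for $|\nabla u(x)|^2+|D^2u(x)|^2$.

This proves (4). It also proves the first part of (5), because $\mu(B_\rho(x))\le C\rho^2$. The second part follows from (4) if $d(x)\ge4$, and from (3) otherwise. ∎

In particular, $u$ is constant if $I=\emptyset$.

Consider the symmetric matrix
$$M_{ik}=\partial_iu\cdot\partial_ku+\big(W(u)-\tfrac12|\nabla u|^2\big)\delta_{ik}.$$
Equation (1) gives $\partial_2M_{i1}=\partial_1M_{i2}$. Hence $M=D^2\Phi$ for some $\Phi\in C^3(\mathbb R^2)$ with $\Phi(0)=0$, and
$$\Delta\Phi=2W(u),\qquad\|D^2\Phi\|\le e(u).$$
On a circle, the tangential component of $D^2\Phi$ is $r^{-1}\Phi_r+r^{-2}\Phi_{\theta\theta}$. Integrating it gives the Pohozaev inequality
$$\mu(B_r)=\int_{\partial B_r}\Phi_r\le r\int_{\partial B_r}e(u). \tag{6}$$

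**Lemma 5** (cf. [3]). *There is $\eta>0$ such that $\mu(B_r(x))\ge\eta r$ for all $x\in I$ and $r\ge1$.*

*Proof.* Take $x=0$ and set $\Theta(r)=\mu(B_r)/r$. Let $r\ge\rho\ge4$, with $\rho$ fixed below. Choose a maximal $2$-separated subset $Z$ of $I\cap B_{3r}$. By (3), $\#Z\le C\mu(B_{4r})$.

If $s\in(r,2r)$ and $\partial B_s$ meets $\{d<\rho\}$, then $|s-|z||<\rho+2$ for some $z\in Z$. These radii have total measure at most $C\rho r\,\Theta(4r)$. This is at most $r/2$ if $\Theta(4r)\le\eta_0:=1/(2C\rho)$.

In that case, average (6) over the remaining radii and use (4) and Fubini's theorem:
$$\mu(B_r)\le4\int_{B_{2r}\cap\{d\ge\rho\}}e(u)\le C\rho^2e^{-c\rho}\mu(B_{4r}).$$
Fix $\rho$ so that the last coefficient is at most $\frac14$. We have shown that
$$\Theta(4r)\ge\min\{\eta_0,\Theta(r)\}\qquad(r\ge\rho).$$
By (3), $\Theta\ge c/(4\rho)$ on $[1,4\rho]$. Induction finishes the proof. ∎

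**Lemma 6.** *There is $\kappa\in(0,1]$ with the following properties.*

*(i) If $r\ge4$ and $d(z)\le r/4$, then the mean of $\Phi$ over $\partial B_r(z)$ is at least $\Phi(z)+\kappa r$.*

*(ii) Let $h\ge4/\kappa$. Suppose that, for some vector $p$,*
$$\Phi(z+y)\le\Phi(z)+p\cdot y+\frac{|y|^2}{2h}\qquad(|y|\le h).$$
*Then $\|D^2\Phi\|\le Ce^{-ch}$ on $\overline B_1(z)$.*

*Proof.* (i) By Lemma 5, the mean minus $\Phi(z)$ equals
$$\int_0^r\frac{\mu(B_t(z))}{2\pi t}\,dt\ge\frac{\log2}{2\pi}\,\mu(B_{r/2}(z))\ge\frac{\eta\log2}{8\pi}\,r.$$

(ii) Take $r=\kappa h$. The mean of $\Phi$ over $\partial B_r(z)$ is at most $\Phi(z)+\kappa r/2$. By (i), $d(z)>\kappa h/4$. Now apply (5). ∎

## 3. Convexity up to a logarithm

Assume (2) from now on.

**Proposition 7.** *$\Phi$ is globally Lipschitz.*

*Proof.* **Step 1.** By (2) and (5), there are squares $Q_n=[-R_n,R_n]^2$, with $R_n\to\infty$, such that $\int_{Q_n}\|D^2\Phi\|\le CR_n$. Choose $x^0\in Q_n$ such that the integrals of $\|D^2\Phi\|$ over the horizontal and vertical segments of $Q_n$ through $x^0$ are at most $C$.

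Let $\Psi_n$ be $\Phi$ minus its tangent affine function at $x^0$. Then $|\Psi_n|\le CR_n$ on these two segments, and
$$\Psi_n(x)=\Psi_n(x_1,x_2^0)+\Psi_n(x_1^0,x_2)+\int_{x_1^0}^{x_1}\!\!\int_{x_2^0}^{x_2}\partial_{12}\Phi.$$
Hence $\operatorname{osc}_{Q_n}\Psi_n\le LR_n/2$, with $L\ge1$ independent of $n$.

**Step 2.** We claim that there are $r_0(L)$ and $C(L)$ such that the following holds. If $\Psi-\Phi$ is affine, $R\ge2r_0$ and $\operatorname{osc}_{\overline B_R(y)}\Psi\le LR$, then $|\nabla\Psi(y)|\le C(L)$.

Take $y=0$. For $r\ge1$ let $\psi(r)=2Lr+1-1/r$, so that $\psi>0$, $0<\psi'\le3L$ and $\psi''=-2r^{-3}$. We first show that, for $r_0$ large,
$$\Psi(x)\le\max_{\overline B_{r_0}}\Psi+\psi(|x|)\qquad(1\le|x|\le R). \tag{7}$$
Otherwise the difference of the two sides has a positive maximum at a point $z$, and necessarily $r_0<|z|<R/2$.

The ball $B_{|z|/2}(z)$ lies in the annulus, and on this ball the Hessian of $\psi(|\cdot|)$ is at most $6L/|z|$. Lemma 6(ii), with $h=|z|/(6L)$, gives $\|D^2\Phi(z)\|\le Ce^{-c|z|/L}$. But at the maximum point the second radial derivative of $\Phi$ is at most $-2|z|^{-3}$. This is impossible if $r_0=r_0(L)$ is large, so (7) holds.

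Since $D^2\Phi$ is bounded, Taylor's formula and (7) on $\partial B_{2r_0}$ give
$$2r_0|\nabla\Psi(0)|\le r_0|\nabla\Psi(0)|+Cr_0^2+\psi(2r_0).$$
This proves the claim.

**Step 3.** Given $y$, take $n$ large and apply the claim to $\Psi_n$ on $B_{R_n/2}(y)$ and on $B_{R_n/2}(0)$. This gives $|\nabla\Phi(y)-\nabla\Phi(0)|\le2C(L)$. ∎

**Proposition 8.** *For all $x,y\in\mathbb R^2$ and $t\in[0,1]$,*
$$\Phi((1-t)x+ty)\le(1-t)\Phi(x)+t\Phi(y)+C\log(2+|x-y|). \tag{8}$$

*Proof.* For $h\ge4/\kappa$ define
$$G(x)=\max_z\Big(\Phi(z)-\frac{|z-x|^2}{2h}\Big).$$
By Proposition 7 the maximum is attained, $G$ is continuous, and $\Phi\le G\le\Phi+Ch$.

Lemma 6(ii) applies at a maximizing point $z$. Use $z\pm q$ as competitors in the definition of $G(x\pm q)$. For $|q|\le1$ this gives
$$G(x+q)+G(x-q)-2G(x)\ge\Phi(z+q)+\Phi(z-q)-2\Phi(z)\ge-Ce^{-ch}|q|^2.$$
Thus $G+Ce^{-ch}|x|^2$ is continuous and locally midpoint convex, hence convex.

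It follows that (8) holds with the error term $Ch+Ce^{-ch}|x-y|^2$. Take $h$ to be a large multiple of $\log(2+|x-y|)$. ∎

## 4. Proof of Theorem 1

Write $\Lambda(x)=\log(2+|x|)$ and $\Phi_R(x)=\Phi(Rx)/R$.

**Step 1: convergence of $\Phi_R$.** By (8) and $\Phi(0)=0$,
$$\Phi(x)\le\Phi(sx)/s+C\Lambda(x) \tag{9}$$
for $1\le s\le2$. Since $\sum_{i\ge0}2^{-i}\Lambda(2^ix)\le C\Lambda(x)$, iteration gives (9) for all $s\ge1$, with a larger constant. Therefore
$$\Phi_R(x)\le\Phi_{R'}(x)+C\Lambda(Rx)/R\qquad(R'\ge R).$$
It follows that $\limsup_R\Phi_R(x)\le\liminf_R\Phi_R(x)$.

The functions $\Phi_R$ are uniformly Lipschitz, so they converge locally uniformly to a positively $1$-homogeneous function $H$. By (9),
$$\Phi\le H+C\Lambda. \tag{10}$$
The nonnegative measures $\mu_R:=\Delta\Phi_R=2RW(u_R)\,dx$ converge weakly to $\Delta H$. By homogeneity, $\Delta H=dr\otimes\mathfrak m$ in polar coordinates, where $\mathfrak m$ is a finite nonnegative measure on the circle.

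**Step 2: finitely many directions.** Since $u$ is nonconstant, $I\ne\emptyset$. If $I$ were bounded, (5) would make $\mu$ finite, contrary to Lemma 5. So $I$ is unbounded.

Suppose $x_n\in I$, $|x_n|\to\infty$ and $x_n/|x_n|\to\xi$. Lemma 5 gives, for $0<r<1$,
$$\Delta H(\overline B_r(\xi))\ge\limsup_n\mu_{|x_n|}(\overline B_r(\xi))\ge\eta r/2.$$
Dividing by $2r$ and letting $r\to0$ yields $\mathfrak m(\{\xi\})\ge\eta/4$. Hence there are only finitely many such limit directions. Call them $\xi_1,\dots,\xi_N$.

By a *subsector* of $S_j$ we mean a closed sector contained in $S_j\cup\{0\}$. In a subsector, $d(x)\ge c|x|$ for large $|x|$. Apply (5), and integrate $D^2\Phi$ along rays and circular arcs. We obtain a well $b_j$ and an affine function $\ell_j(x)=p_j\cdot x+q_j$ such that, in each subsector,
$$|u-b_j|+|\nabla u|+|D^2u|+|\Phi-\ell_j|+|\nabla\Phi-p_j|\le Ce^{-c|x|}. \tag{11}$$

Thus $H=p_j\cdot x$ in $S_j$. Since $H$ is continuous,
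$$p_j-p_{j-1}=\tau_j\nu_j,\qquad\text{where }\tau_j=\mathfrak m(\{\xi_j\})>0. \tag{12}$$
Summing over $j$ gives $\sum\tau_j\xi_j=0$, and in particular $N\ge2$. This proves (c).

**Step 3: a lower bound for $\Phi$.** Let $\hat\xi$ be the unit bisector of $S_j$. Given $x$, put $y=C_0|x|\hat\xi$. If $C_0$ is a large constant, both $y$ and $2y-x$ lie in a fixed subsector of $S_j$. By (8) and (11),
$$\Phi(x)\ge2\Phi(y)-\Phi(2y-x)-C\Lambda(x)\ge p_j\cdot x-C\Lambda(x).$$
This holds for every $j$. Together with (10) it gives $|\Phi-H|\le C\Lambda$.

**Step 4: localization.** Let $z\in I$ and suppose $r=\operatorname{dist}(z,\Sigma)\ge4$. Then $H$ is linear on $B_r(z)$, and $r\le|z|$. By Lemma 6(i),
$$\kappa r\le2\sup_{B_r(z)}|\Phi-H|\le C\Lambda(z).$$
This is the first assertion of (a).

A point of $I$ nearest to $x$ has norm at most $2|x|+C$. Hence
$$d(x)\ge\operatorname{dist}(x,\Sigma)-C\Lambda(x).$$
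Suppose $x\in S_j$, $|x|$ is large and the right side is positive. Then the circular arc from $x$ to the bisector of $S_j$ misses $I$, so the well nearest to $u(x)$ is $b_j$. The second assertion of (a) now follows from (5) at such points, and from the boundedness of $u$ and $\nabla u$ at all other points.

Integrating gives $\int_{B_R}|u-u_\infty|\le CR\log R$, which is (b). ∎

## 5. Proof of Theorem 2

Comparison with a map equal to a well in $B_{R-1}$ gives $E(u,B_R)\le CR$. So Theorem 1 applies.

Fix $j$ and write $a=b_{j-1}$, $b=b_j$, $\tau=\tau_j$ and $\sigma=\sigma(a,b)$. Let $\beta_0(t)=a$ for $t<0$ and $\beta_0(t)=b$ for $t\ge0$.

Use coordinates $(s,t)$ in the directions $(\xi_j,\nu_j)$. By (12), we may shift $t$ by a constant so that $\ell_j-\ell_{j-1}=\tau t$. Choose $\alpha\in(0,1)$ so small that (11) applies in $\{\alpha s/2\le|t|\le3\alpha s\}$ for large $s$. From now on $s$ is large. Put
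$$J(s)=\int_{-\alpha s}^{\alpha s}\big(\tfrac12|u_t|^2+W(u)\big)\,dt,\qquad k(s)=\int_{-\alpha s}^{\alpha s}|u_s|^2\,dt.$$

We have $\Phi_{tt}=\frac12|u_t|^2+W(u)-\frac12|u_s|^2$ and $t\Phi_{tt}=(t\Phi_t-\Phi)_t$. So (11) gives the following Hamiltonian identities (cf. [7]):
$$J(s)-\tfrac12k(s)=\tau+O(e^{-cs}),\qquad\int_{-\alpha s}^{\alpha s}t\,\Phi_{tt}\,dt=O(e^{-cs}). \tag{13}$$
The definition of $\sigma$ gives $J(s)\ge\sigma-O(e^{-cs})$.

Let $T=T(s',s'')=\{s'<s<s'',\ |t|<\alpha s\}$, and let $T'$ be the part of $T$ within distance $1$ of $\partial T$. For a bounded Lipschitz map $V$, compare $u$ with $u+\min\{1,\operatorname{dist}(\cdot,\partial T)\}(V-u)$. For every measurable $\beta:T\to A$ we obtain
$$E(u,T)\le E(V,T)+C\int_{T'}\big(|\nabla u|^2+|\nabla V|^2+|u-\beta|^2+|V-\beta|^2\big). \tag{14}$$
Here $C$ depends on $\sup|V|$. We used that $W(p)\le C|p-a'|^2$ for bounded $p$ and every $a'\in A$.

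**Step 1: $\tau=\sigma$.** Given $\varepsilon>0$, choose a Lipschitz curve $\gamma$ equal to $\beta_0$ outside a bounded interval, with $\mathcal J(\gamma)\le\sigma+\varepsilon$. Apply (14) on $T(R,2R)$ with $V=\gamma(t)$ and $\beta=\beta_0(t)$. By Theorem 1(a),
$$\int_R^{2R}\big(J+\tfrac12k\big)\,ds\le(\sigma+\varepsilon)R+C_\varepsilon\log R.$$
Hence the averages of $J$ and $k$ over $[R,2R]$ tend to $\sigma$ and $0$ respectively. By (13), $\tau=\sigma$. In particular $a\ne b$, and
$$J(s)=\sigma+\tfrac12k(s)+O(e^{-cs}). \tag{15}$$

From now on assume (T).

**Step 2: slices with small $k$.** Choose $\varepsilon_0\in(0,1)$ smaller than all of the following numbers:

- $\sigma(a,a')+\sigma(a',b)-\sigma$, for $a'\in A\setminus\{a,b\}$;
- $2\sigma(a',p)$, for $a'\in A$ and $|p-a'|\ge\delta$.

Call $s$ *good* if $k(s)\le\varepsilon_0$. The set $I_s=\{t:|t|\le\alpha s,\ (s,t)\in I\}$ is nonempty because $a\ne b$. We claim that its diameter is at most a constant $D$ for all good $s$.

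Suppose $t_1,t_2\in I_s$ and $t_2-t_1>D$. Some $t_*\in(t_1,t_2)$ satisfies $W(u(s,t_*))\le(\sigma+1)/D$. If $D$ is large, then $\sigma(u(s,t_*),a')<\varepsilon_0/8$ for some well $a'$.

Split the slice at $t_*$. Split it also at $t_1$ if $a'=a$, and at $t_2$ if $a'=b$. In every case the choice of $\varepsilon_0$ gives $J(s)\ge\sigma+\frac34\varepsilon_0-O(e^{-cs})$. This contradicts (15) and proves the claim.

Choose $t(s)\in I_s$. By Theorem 1, $|t(s)|\le C\log s$. For good $s$, the claim and the bounds on $J$ and $k$ give
$$\int_{-\alpha s}^{\alpha s}\big(|\nabla u|^2+|u-\beta_0(t-t(s))|^2\big)\,dt\le C. \tag{16}$$

Suppose all points of $[s,s']$ are good and $s'-s\le1$. Then $\|u(s,\cdot)-u(s',\cdot)\|_{L^2(-\alpha s,\alpha s)}\le1$, so (16) implies
$$|t(s)-t(s')|\le C. \tag{17}$$

**Step 3: $k(s)\to0$.** Since $\Delta u_s=D^2W(u)u_s$, local estimates give
$$k(s)\le C\int_{s-1}^{s+1}k+O(e^{-cs}). \tag{18}$$
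By Step 1 there are therefore $s_n\to\infty$ with $\sup_{|s-s_n|\le1}k(s)\to0$. We may assume that $s_1$ is large and that all these values of $s$ are good.

Along a subsequence, $u(s_n,t(s_n)+\cdot)$ converges in $C^1_{\rm loc}$ to a curve $U$. By (15), (16) and Fatou's lemma, $\mathcal J(U)\le\sigma$ and $f:=|U'|^2+|U-\beta_0|^2\in L^1(\mathbb R)$.

Let $g$ be the affine function with $g(s_1)=t(s_1)$ and $g(s_n)=t(s_n)$. Then $|g'|\le Cs_n^{-1}\log s_n$ for large $n$, and $|g(s)|\le\alpha s/2$ on $[s_1,s_n]$. Apply (14) on $T(s_1,s_n)$ with $V=U(t-g(s))$ and $\beta=\beta_0(t-g(s))$. First,
$$E(V,T)\le(\sigma+C|g'|^2)(s_n-s_1)\le\sigma(s_n-s_1)+C.$$

Next, the integral over $T'$ is bounded independently of $n$. Near the vertical sides this follows from (16), (17) and $f\in L^1$. Near the slanted sides it follows from (11), $f\in L^1$ and $|g'|\le\alpha/2$.

On the other hand, (15) gives
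$$E(u,T)=\sigma(s_n-s_1)+\int_{s_1}^{s_n}k+O(1).$$
Hence $\int_{s_1}^\infty k<\infty$, and (18) yields $k(s)\to0$.

**Step 4: proof of (a).** All large $s$ are now good. By (17), $|t(s)-t(s')|\le C(1+|s-s'|)$. Since $\operatorname{diam}I_{s'}\le D$, it follows that
$$d(s,t)\ge c|t-t(s)|-C\qquad(|t|\le\alpha s).$$
By (5), $|\Phi_{tt}|\le Ce^{-c|t-t(s)|}$ there. The two identities (13) now give
$$(\tau+o(1))\,t(s)=-\int_{-\alpha s}^{\alpha s}(t-t(s))\,\Phi_{tt}\,dt+o(1)=O(1).$$

This holds for every $j$, so $I$ lies within bounded distance of $\Sigma$. The upper bounds in (a) follow as in Step 4 of Section 4.

For the lower bound, note that $\operatorname{dist}(u,A)\ge\delta/2$ on an interval of fixed length around $t(s)$, for every large $s$. Hence $\int_{B_R}|u-u_\infty|\ge cR$.

**Step 5: the limit set.** Let $\zeta=\zeta_0(t/s)$, where $\zeta_0\in C_c^\infty(-2\alpha,2\alpha)$ equals $1$ on $[-\alpha,\alpha]$. Define the curves
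$$w^s(t)=\beta_0(t)+\zeta\,\big(u(s,t)-\beta_0(t)\big).$$
They lie in the affine space $\mathcal X=\bar\beta+H^2(\mathbb R;\mathbb R^m)$, where $\bar\beta$ is smooth and equals $\beta_0$ outside $[-1,1]$.

By Step 4, (5) and the $C^{2,1/2}$ bound, the continuous path $s\mapsto w^s$ is precompact in $\mathcal X$. Its limit set $\omega$ as $s\to\infty$ is therefore nonempty, compact and connected. By (15) and Step 3, every $U\in\omega$ is a minimizing connection. This proves (b).

The second identity in (13) gives
$$\int_{\mathbb R} t\,\big(\tfrac12|U'|^2+W(U)\big)\,dt=0\qquad(U\in\omega).$$
Hence no two distinct elements of $\omega$ are translates of each other. If there are at most countably many connections up to translation, then $\omega$ is countable and connected, so it is a point.

**Step 6: the case $m\le2$.** We adapt the idea of Hale and Raugel [8] for one-dimensional kernels, and derive an inequality of Łojasiewicz–Simon type [12]. Suppose that $\omega$ is not a point, and fix $U\in\omega$.

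The map $F(v)=-v''+\nabla W(v)$ is $C^1$ from $\mathcal X$ to $L^2$ and vanishes on minimizing connections. The operator $\mathcal L=F'(U)$ is self-adjoint and Fredholm, because $D^2W(U(t))$ has positive definite limits as $t\to\pm\infty$.

Fix a large $t_0$. An element of $\ker\mathcal L$ that vanishes at $t_0$ vanishes on $[t_0,\infty)$, by integration by parts, and hence everywhere. So $\dim\ker\mathcal L\le m\le2$. Since $U'\in\ker\mathcal L$, there is $\chi\in L^2$ such that
$$\|\phi\|_{H^2}\le C\big(\|\mathcal L\phi\|_{L^2}+|\langle\phi,\chi\rangle|\big)\qquad\text{whenever }\langle\phi,U'\rangle=0.$$

By the implicit function theorem, each $v$ near $U$ has a translate $\hat v$, depending continuously on $v$, with $\langle\hat v-U,U'\rangle=0$ and $\hat U=U$. Put $\pi(v)=\langle\hat v-U,\chi\rangle$. Since $F$ is $C^1$, in a small open neighbourhood $\mathcal N$ of $U$ we have
$$\|\hat v_1-\hat v_2\|_{H^2}\le C\big(\|F(\hat v_1)-F(\hat v_2)\|_{L^2}+|\pi(v_1)-\pi(v_2)|\big). \tag{19}$$
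By Step 5, $\pi$ is therefore injective on $\omega\cap\mathcal N$.

In a compact connected metric space with more than one point, every nonempty open set contains a connected set with more than one point. Let $\omega'\subset\omega\cap\mathcal N$ be such a set. Then $\pi(\omega')$ is a nontrivial interval. Choose $U_*\in\omega'$ with $\pi(U_*)$ in its interior. Choose a closed ball $\mathcal B\subset\mathcal N$ about $U_*$ with $\pi(\mathcal B)\subset\pi(\omega')$ and $\omega\not\subset\mathcal B$.

For $v\in\mathcal B$, take $V\in\omega'$ with $\pi(V)=\pi(v)$. Since $\hat V$ is a critical point of $\mathcal J$, (19) gives
$$\mathcal J(v)-\sigma\le C\|\hat v-\hat V\|_{H^1}^2\le C\|F(v)\|_{L^2}^2. \tag{20}$$

Set $K(s)=\int\zeta^2|u_s|^2\,dt=k(s)+O(e^{-cs})$. By (1) and (11), $F(w^s)=\zeta u_{ss}+O(e^{-cs})$ in $L^2$. Thus (15) and (20) imply
$$K(s)\le C\int\zeta^2|u_{ss}|^2\,dt+O(e^{-cs})\qquad\text{when }w^s\in\mathcal B. \tag{21}$$

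Next, $\Delta|u_s|^2=2|\nabla u_s|^2+2D^2W(u)(u_s,u_s)$ in distributions. Multiplying by $\zeta^2$ and integrating in $t$ gives
$$\tfrac12K''=\int\zeta^2|u_{ss}|^2\,dt+\int\Big(|(\zeta u_s)_t|^2+D^2W(w^s)(\zeta u_s,\zeta u_s)\Big)dt+O(e^{-cs}).$$
The second integral is at least $-o(1)K$. Indeed, $w^s$ approaches $\omega$ uniformly, and the second variation of $\mathcal J$ is nonnegative at each point of $\omega$.

Together with (21), this gives $K''\ge c_1^2K-Ce^{-c_2s}$ when $w^s\in\mathcal B$, where we may take $0<c_1<c_2$. For $C'$ large, $\tilde K=K+C'e^{-c_2s}$ then satisfies $\tilde K''\ge c_1^2\tilde K$. So if $w^s\in\mathcal B$ for all $s\in[s',s'']$, then
$$\tilde K(s)\le\tilde K(s')e^{-c_1(s-s')}+\tilde K(s'')e^{-c_1(s''-s)}.$$
We have $\|\partial_sw^s\|_{L^2}\le K^{1/2}+O(e^{-cs})$ and $\tilde K(s)\to0$. Therefore $\|w^{s''}-w^{s'}\|_{L^2}\to0$ as $s'\to\infty$, uniformly over such intervals.

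Finally, take $s'_n\to\infty$ with $w^{s'_n}\to U_*$. Let $s''_n$ be the first later time at which the path reaches $\partial\mathcal B$; it exists because $\omega\not\subset\mathcal B$. Then $w^{s''_n}\to U_*$ in $L^2$, and by precompactness also in $\mathcal X$. This contradicts $w^{s''_n}\in\partial\mathcal B$, and (c) is proved. ∎

## 6. Proof of Theorem 3

In this section points are written $(x,y)$, $u=(v,w)$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R)$. Put $f(r)=1-r^2$ and $g(r)=|r|(1-r^2)$, so that
$$2W=f(v)^2+g(w)^2+f(v)^2f(w)^2.$$
The wells are the six points of $\{\pm1\}\times\{0,\pm1\}$, and they are nondegenerate. We construct a minimizer in which the phases with $w=0$ form layers of logarithmic thickness.

Let $P'=f$ and $Q'=g$, and define
$$\mathcal R(u)=\frac12\int_{\mathbb R^2}\Big((v_x-f(v))^2+(w_y-g(w))^2+v_y^2+w_x^2+f(v)^2f(w)^2\Big).$$
Its density is $e(u)-\partial_xP(v)-\partial_yQ(w)$. If $\mathcal R(u)<\infty$, then $w_x\in L^2(\mathbb R^2)$, and the Cauchy–Schwarz inequality gives
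$$\|w(x,\cdot)-w(x',\cdot)\|^2\le2\mathcal R(u)|x-x'|,\qquad\|w(x,\cdot)-w(0,\cdot)\|^2=o(|x|)\ \text{ as }|x|\to\infty. \tag{22}$$
The same holds for the horizontal slices of $v$.

Let $\mathcal C$ be the set of $u\in H^1_{\rm loc}(\mathbb R^2;[-1,1]^2)$ such that $\mathcal R(u)<\infty$ and the traces $v(\cdot,0)-\operatorname{sgn}$ and $w(0,\cdot)-\operatorname{sgn}$ lie in $L^2(\mathbb R)$. By (22), $\mathcal C$ is translation invariant.

**Step 1: $\mathcal C$ is nonempty.** Take $v=\tanh x$ and $w=\sinh y/\sqrt{x^2+\cosh^2y}$. Direct computation gives $v_x=f(v)$ and
$$0\le w_y-g(w)\le\frac{e^{-|y|}}{\sqrt{1+x^2}},\qquad|w_x|\le\frac{g(w)}{\sqrt{1+x^2}},\qquad f(w)\le\frac{1+x^2}{\cosh^2y}.$$
Also $\int g(w)^2\,dy\le\int g(w)w_y\,dy=\frac12$. Hence $(v,w)\in\mathcal C$.

**Step 2: locating the transitions.** Let $u\in\mathcal C$ with $\mathcal R(u)\le\mathcal R_0:=\inf_{\mathcal C}\mathcal R+1$. We claim that there are continuous functions $X(y)$ and $Y_-(x)\le Y_+(x)$ such that
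$$\begin{aligned}&\|v(\cdot,y)-\operatorname{sgn}(\cdot-X(y))\|\le C,\\&\big\|w(x,\cdot)-\tfrac12\operatorname{sgn}(\cdot-Y_-(x))-\tfrac12\operatorname{sgn}(\cdot-Y_+(x))\big\|\le C,\end{aligned} \tag{23}$$
with $C$ independent of $u$.

Put $\rho(x)=\|w_y(x,\cdot)-g(w(x,\cdot))\|^2$, so that $\int\rho\le2\mathcal R_0$. For almost every $x$, the slice satisfies $w-\operatorname{sgn}\in L^2$ and $w_y\in L^2$. It therefore has limits $\pm1$, and
$$\int\big(w_y^2+g(w)^2\big)\,dy=\rho(x)+1.$$

Where $w_y<0$ we have $g(w)|w_y|\le\frac14(w_y-g(w))^2$. So the negative variation of $Q(w)$ along the slice is at most $\rho(x)/4$. Hence there is an absolute constant $\varepsilon>0$ such that, if $\rho(x)\le\varepsilon$, the slice never falls by $\frac14$ below an earlier value.

For such $x$, let $Y_\pm$ be the first points where $w=\pm\frac12$. Then $w\le-\frac12$ before $Y_-$, $-\frac34\le w\le\frac12$ between $Y_-$ and $Y_+$, and $w\ge\frac14$ after $Y_+$. The function in the second line of (23) is thus pointwise bounded by $Cg(w)$, which proves that line for this $x$.

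Let $l=1+2\mathcal R_0/\varepsilon$, and choose one such $x$ in each interval $[2il,(2i+1)l]$, $i\in\mathbb Z$. The squared $L^2$ distance between two step functions of the above form is comparable to $|Y_--Y_-'|+|Y_+-Y_+'|$. By (22), consecutive values of $Y_\pm$ therefore differ by at most $C$. Linear interpolation and (22) then give the second line of (23) for every $x$.

The argument for $v$ is the same, using the first zero of the slice. Finally, (22) and (23) show that $X(y)=o(|y|)$ and $Y_\pm(x)=o(|x|)$ at infinity.

**Step 3: existence of a minimizer.** By Step 2, the continuous function $x-X(Y_+(x))$ has a zero $x_0$. Translate the point $(x_0,Y_+(x_0))$ to the origin. In this way we obtain a minimizing sequence $u_n$ for $\mathcal R$ in $\mathcal C$, and numbers $y_n\ge0$, with
$$\|v_n(\cdot,0)-\operatorname{sgn}\|\le C,\qquad\big\|w_n(0,\cdot)-\tfrac12\operatorname{sgn}-\tfrac12\operatorname{sgn}(\cdot+y_n)\big\|\le C.$$

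Along a subsequence, $u_n\rightharpoonup u$ in $H^1_{\rm loc}$, the traces converge in $L^2_{\rm loc}$, and $y_n$ converges in $[0,\infty]$. By lower semicontinuity, $\mathcal R(u)\le\inf_{\mathcal C}\mathcal R$ and $v(\cdot,0)-\operatorname{sgn}\in L^2$. If $y_n$ is bounded, then $u\in\mathcal C$.

Suppose instead that $y_n\to\infty$. Then $w(0,\cdot)\in L^2(-\infty,0)$, and
$$\int_{-2R}^{-R}\sup_{|x|\le R}w^2\,dy\le C+2R\int_{\{y<-R\}}w_x^2=o(R).$$
Also $\|v(\cdot,y)-\operatorname{sgn}\|^2=o(R)$ uniformly for $y\in(-2R,-R)$. So for large $R$ and at least half of these $y$, we have $|w|\le\frac12$ on $[-R,R]\times\{y\}$, while $v$ passes from $-\frac12$ to $\frac12$ there.

On such a segment,
$$(v_x-f(v))^2+f(v)^2f(w)^2\ge c\,\big(v_x^2+f(v)^2\big)\ge2c\,|\partial_xP(v)|.$$
Integrating gives $\mathcal R(u)\ge c'R$ for all large $R$, a contradiction. Hence $u$ minimizes $\mathcal R$ in $\mathcal C$.

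Given $\phi\in C_c^1(\Omega;\mathbb R^2)$, truncate the components of $u+\phi$ to $[-1,1]$. This does not increase the energy, and the resulting map $\tilde u$ lies in $\mathcal C$. The densities of $E$ and $\mathcal R$ differ by a divergence, so
$$E(\tilde u,\Omega)-E(u,\Omega)=\mathcal R(\tilde u)-\mathcal R(u)\ge0.$$
Thus $u$ is a bounded minimizer, and hence a smooth solution of (1). By (22) and its analogue for $v$, the blow-down of $u$ is $(\operatorname{sgn}x,\operatorname{sgn}y)$.

**Step 4: the lower bound.** Let $R$ be large and $x\in[R/4,R/2]$. By Theorem 1(a), $w(x,\pm R/4)$ is close to $\pm1$. So $w(x,y_0)=0$ for some $|y_0|<R/4$.

Since $|w_y|\le|w|+|w_y-g(w)|$, the Gronwall and Cauchy–Schwarz inequalities give
$$|w(x,y_0+t)|\le e^{|t|}\rho(x)^{1/2}.$$
For at least half of the $x\in[R/4,R/2]$ we have $\rho(x)\le C/R$. For these $x$, it follows that $|w(x,y_0+t)|\le\frac12$ whenever $|t|\le\frac12\log R-C$.

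Therefore $\int_{B_R}|u-u_\infty|\ge cR\log R$. Rescaling proves the theorem. ∎

## References

1. N. D. Alikakos, Z. Geng, *On the triple junction problem on the plane without symmetry hypotheses*, arXiv:2210.17134.
2. N. D. Alikakos, G. Fusco, Z. Geng, *On the planar four-junction solution to a vector-valued Allen–Cahn system*, arXiv:2611.20042.
3. F. Bethuel, *Asymptotics for two-dimensional vectorial Allen–Cahn systems*, Acta Math. 234 (2025), 189–314.
4. Z. Geng, *Uniqueness of the blow-down limit for triple junction problem*, arXiv:2404.02859.
5. Z. Geng, *Rigidity results for a triple junction solution of Allen–Cahn system*, arXiv:2412.02954.
6. Z. Geng, *Classification of minimizing solutions to a two-dimensional Allen–Cahn system*, arXiv:2607.19671.
7. C. Gui, *Hamiltonian identities for elliptic partial differential equations*, J. Funct. Anal. 254 (2008).
8. J. K. Hale, G. Raugel, *Convergence in gradient-like systems with applications to PDE*, Z. Angew. Math. Phys. 43 (1992).
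9. *Half-space minimizing solutions of a two dimensional Allen–Cahn system*, arXiv:2512.24610.
10. J.-M. Lasry, P.-L. Lions, *A remark on regularization in Hilbert spaces*, Israel J. Math. 55 (1986).
11. É. Sandier, P. Sternberg, *Allen–Cahn solutions with triple junction structure at infinity*, arXiv:2305.13474.
12. L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).
13. P. Smyrnelis, *Gradient estimates for semilinear elliptic systems and other related results*, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).
14. K. Wang, *Some remarks on the structure of finite Morse index solutions to the Allen–Cahn equation in $\mathbb R^2$*, arXiv:1506.00499.
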